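\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem*{primeC}{Theorem C$'$}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\par\noindent\textit{Proof of the claim:} }{\hfill$\blacksquare$\medskip}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\F}{\mathbf{F}}
\newcommand{\eps}{\varepsilon}

\title{A closed Weyl-transitive automorphism group\\ need not be strongly transitive}
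\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Delta$ be a locally finite thick building. We show that a closed Weyl-transitive group of automorphisms of $\Delta$ can fail to be strongly transitive, which settles a problem left open by Caprace and Radu. There are examples in every irreducible right-angled type of rank at least~$3$. Some of them act on hyperbolic buildings and are not strongly transitive with respect to any system of apartments. We also prove that irreducible simply laced buildings behave in the opposite way when their characteristic is large in terms of the diagram. There, every closed chamber-transitive group is strongly transitive on the complete system of apartments, and so is every closed non-discrete panel-transitive group.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Delta$ be a locally finite thick building of type $(W,S)$, with $S$ finite. We regard $\Delta$ as a set of chambers with a Weyl distance $\delta\colon \Delta\times\Delta\to W$, and we refer to \cite{AB08} for the general theory. An \textbf{apartment} is any subset isometric to $W$. We write $m_{st}$ for the order of $st$. The type is \textbf{right-angled} if $m_{st}\in\{2,\infty\}$ for all $s\ne t$, and \textbf{simply laced} if $m_{st}\in\{2,3\}$ for all $s\neq t$. If all panels have the same number of chambers, this number is the \textbf{thickness} of $\Delta$.

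The group $\Aut(\Delta)^+$ of type-preserving automorphisms is locally compact for the topology of pointwise convergence. A subgroup is \textbf{Weyl-transitive} if, for each $w\in W$, it is transitive on the pairs $(x,y)$ with $\delta(x,y)=w$. It is \textbf{strongly transitive} if it is transitive on the pairs $(A,x)$ where $A$ is an apartment and $x\in A$. Between the two lies strong transitivity \textbf{with respect to some system of apartments}, where $A$ only ranges over that system. Weyl-transitivity amounts to a Bruhat decomposition of the group, and the intermediate notion to a BN-pair.

Here is what is known about the comparison of these notions.
\begin{enumerate}[(1)]
\item They coincide when $\Delta$ is spherical.
\item Following a suggestion of Tits, Abramenko and Brown \cite{AB07} found Weyl-transitive groups that are not strongly transitive with respect to any system of apartments; see also \cite{AZ}. These groups are dense in strongly transitive ones, and are not closed.
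\item When $\Delta$ is affine, closed Weyl-transitive groups are strongly transitive. This rests on work of Caprace and Ciobotaru \cite{CC}; see \cite[\S6.1]{CR} and \cite[Theorem~5.16]{Kra}.
\item For the other types, Caprace and Radu \cite[\S6.1]{CR} considered it likely that there are closed Weyl-transitive groups that are not strongly transitive, but knew no example. Closed Weyl-transitive groups are also the setting of the recent work \cite{CT}, where the condition is described as formally weaker than strong transitivity.
\end{enumerate}

Our first result provides the missing examples.

\begin{maintheorem}\label{thm:A}
Let $(W,S)$ be irreducible and right-angled with $|S|\geq 3$, let $n\geq 3$ be a prime power, and let $\Delta$ be the building of type $(W,S)$ and thickness $n$. Then $\Aut(\Delta)^+$ has a closed subgroup which is Weyl-transitive but not strongly transitive.
\end{maintheorem}

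By (1) and (3), no such group exists when $|S|\leq 2$. The groups have to be proper subgroups, since $\Aut(\Delta)^+$ is strongly transitive \cite[Proposition~6.1]{Cap}. One can also lose the BN-pair, so that the phenomenon in (2) occurs among closed groups.

\begin{maintheorem}\label{thm:B}
Let $W$ be the reflection group of a right-angled hyperbolic polygon with at least $8$ sides. There are a locally finite thick building $\Delta$ of this type and a closed Weyl-transitive subgroup of $\Aut(\Delta)^+$ which is not strongly transitive with respect to any system of apartments.
\end{maintheorem}

One might now expect examples whenever $W$ is neither spherical nor affine. The next theorem, whose proof takes up most of the paper, rules them out in a large class of such buildings.

\begin{maintheorem}\label{thm:C}
For each irreducible simply laced $(W,S)$ with $|S|\geq 2$, there is a constant $p_0$ with the following property. Let $\Delta$ be a thick building of type $(W,S)$ and finite thickness $q+1$, where all prime divisors of $q$ exceed $p_0$. Then every closed chamber-transitive subgroup of $\Aut(\Delta)^+$ is strongly transitive.
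\end{maintheorem}

\begin{maincorollary}\label{cor:D}
Let $\Delta$ be as in Theorem~\ref{thm:C}, and let $G\leq\Aut(\Delta)^+$ be closed and transitive on the panels of each type. Then at least one of the following holds:
\begin{enumerate}[(a)]
\item $G$ is strongly transitive;
\item $G$ is discrete.
\end{enumerate}
\end{maincorollary}

The diagram is arbitrary here (it can be $E_{10}$, or any complete graph), and $\Delta$ is not assumed to come from a Kac--Moody group. The closest earlier results concern spherical and affine types. Chamber-transitive subgroups of finite groups of Lie type were determined by Seitz \cite{Sei}, and chamber-transitive lattices on Bruhat--Tits buildings by Kantor, Liebler and Tits \cite{KLT}. Radu \cite{Rad19}, building on work of Van Maldeghem and Van Steen, proved for every $q$ that an $\tilde A_2$-building with a non-discrete panel-transitive group is Bruhat--Tits. We use two steps of his proof: a counting argument with elations (\S\ref{sub:panel}), and the appeal to Kantor's theorem on flag-transitive planes (\S\ref{sub:torus}). The latter depends on the classification of finite simple groups.

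The idea of obtaining a BN-pair from rank~$2$ data by means of a $p'$-complement goes back to Niles \cite{Nil}. In our situation it yields one apartment with a transitive stabilizer. The main work is to reach all the other apartments. Outside the spherical and affine cases, a finite subset of an apartment need not lie in the convex hull of two chambers, so an induction along galleries is not enough. We use an induction on the heights of roots, together with a separate argument inside affine residues. We do not know whether closed Weyl-transitive groups are strongly transitive in simply laced type for small primes, or in the other types with all $m_{st}$ finite.

\section{Preliminaries about roots}\label{sec:roots}

In this section $(W,S)$ is simply laced. The results are only needed in \S\ref{sec:simply}.

Let $Q=\bigoplus_{s\in S}\mathbf Z\alpha_s$. We give it the symmetric bilinear form for which $(\alpha_s,\alpha_t)$ is $2$, $0$ or $-1$ according as $m_{st}$ is $1$, $2$ or $3$. The \textbf{roots} are the vectors $w\alpha_s$, and $r_\alpha(v)=v-(v,\alpha)\alpha$ is the reflection in a root $\alpha$. We identify $\alpha$ with the half-apartment $\{w\in W\mid w^{-1}\alpha>0\}$, so the positive roots are those containing $1$. If $\alpha=w\alpha_s$, then $w\in\alpha$ and $ws\notin\alpha$, and we say that $ws$ is \textbf{just beyond} $\alpha$. For $E\subseteq W$, the convex hull $\conv(E)$ is the intersection of the roots containing $E$. We write $\Phi(E)$ for the set of positive roots that do not contain $E$.

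Two roots $\alpha,\beta$ \textbf{cross} if the four sets $\pm\alpha\cap\pm\beta$ are non-empty. For positive roots, $\alpha$ \textbf{dominates} $\beta$ if $\beta\subsetneq\alpha$. We use the following facts.
\begin{enumerate}[(R1)]
\item Two roots $\alpha,\beta$ cross if and only if $|(\alpha,\beta)|\leq 1$, and one contains the other if and only if $(\alpha,\beta)\geq 2$; see \cite{BH,Fu}. In particular, positive roots with $(\alpha,\beta)\leq-2$ satisfy $-\alpha\subseteq\beta$.
\item If $\alpha$ dominates $\beta$, then $\alpha-\beta$ is a non-negative combination of the $\alpha_s$; see \cite{Fu}.
\item Let $\alpha=w\alpha_s$ be positive. The roots dominated by $\alpha$ belong to $\Phi(w)$, and every other root of $\Phi(w)$ crosses $\alpha$. Moreover $\Phi(ws)=\Phi(w)\cup\{\alpha\}$. This is seen by locating the three chambers $1$, $w$ and $ws$.
\item Let $F=wW_J$ be an \textbf{affine residue}, meaning that $J$ is irreducible of affine type. The \textbf{roots of $F$} are those whose wall separates $F$. They are orthogonal to the null root $\theta$ of $F$, which is a primitive vector of $Q$ with non-negative coefficients. If $\eps$ is a root of $F$, then the vectors $\eps+k\theta$ with $k\in\mathbf Z$ form an increasing sequence of roots of $F$. The product of two roots of $F$ lies in $[-2,2]$, and it equals $2$ exactly when they differ by a multiple of $\theta$. See \cite[Chapters~5 and~6]{Kac}.
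\end{enumerate}

We fix a linear form $\hgt$ on $Q\otimes\mathbf R$, the \textbf{height}, whose values on the $\alpha_s$ are positive and linearly independent over $\mathbf Q$. It is injective on $Q\otimes \mathbf Q$, and only finitely many positive roots have height below a given bound.

\begin{lemma}\label{lem:height}
Let $\alpha$ be a positive root.
\begin{enumerate}[(i)]
\item Suppose that $\alpha=\beta+\gamma$ with $\beta,\gamma$ positive roots. Then there is a residue $R\subseteq W$ of type $A_2$, with positive roots $\alpha,\beta,\gamma$, such that all roots in $\Phi(R)$ have height at most $\hgt\alpha$.
\item There is a chamber $y$ just beyond $\alpha$ such that all roots in $\Phi(y)$ have height at most $\hgt\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (i). We have $(\beta,\gamma)=-1$. Let $\xi$ be the average of $\hgt$ under the group $\langle r_\beta,r_\gamma\rangle$. It lies in the Tits cone, which is convex. It is the composite of $\hgt$ with the orthogonal projection onto $\{\beta,\gamma\}^\perp$, so the only roots on which it vanishes are $\pm\alpha,\pm\beta,\pm\gamma$. The chambers whose closure contains $\xi$ therefore form a residue $R$ of type $A_2$ with these roots. Explicitly,
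$$\xi(v)=\hgt v-a(v,\beta)-b(v,\gamma),\qquad a=\tfrac13\hgt(2\beta+\gamma),\quad b=\tfrac13\hgt(\beta+2\gamma).$$
A root $\eps\in\Phi(R)\setminus\{\alpha,\beta,\gamma\}$ is disjoint from $R$ and satisfies $\xi(\eps)<0$. If $(\eps,\beta)$ and $(\eps,\gamma)$ are at most $1$, this gives $\hgt\eps<a+b=\hgt\alpha$. If, say, $(\eps,\beta)\geq 2$, then $\beta$ dominates $\eps$ because $\beta$ meets $R$. In that case $\hgt\eps<\hgt\beta$ by (R2).

Assertion (ii) is clear if $\alpha$ is simple. Otherwise it follows from (i) as soon as $\alpha$ is a sum of two positive roots, so let us find such a sum. Write $\alpha=w\alpha_s$ with $w\neq1$ of minimal length, and choose $t$ with $w\alpha_t<0$. Then $t\neq s$, and $m_{st}=3$ by minimality. The root $w(\alpha_s+\alpha_t)=wt\alpha_s$ is positive, since otherwise $\alpha=(wts)\alpha_t$ with $wts$ shorter than $w$. Hence $\alpha=w(\alpha_s+\alpha_t)+(-w\alpha_t)$ is as required.
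\end{proof}

\begin{lemma}\label{lem:split}
There is a constant $\kappa$ such that, if $\alpha$ dominates $\eps$ and $(\alpha,\eps)>\kappa$, then at least one of the following holds:
\begin{enumerate}[(a)]
\item $\alpha$ is a sum of two roots that both dominate $\eps$;
\item $\alpha=w\alpha_s$ and $\eps$ is a root of an affine residue $wW_J$ with $s\notin J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the set of positive roots $\eta$ with $(\eta,\alpha_t)\leq 1$ for all $t\in S$. We first show that only finitely many elements of $\mathcal X$ have non-affine support. Otherwise infinitely many have the same non-affine support $J$, which is connected. Apply Dickson's lemma to their coefficients and to the non-negative integers $1-(\eta,\alpha_t)$. We obtain two of them, $\eta\neq\eta'$, such that $v=\eta'-\eta$ has non-negative coefficients and $(v,\alpha_t)\leq0$ for all $t$. Since $(v,\eta+\eta')=2-2=0$, we have $(v,\alpha_t)=0$ for all $t\in J$. Then $J$ is affine by \cite[Theorem~4.3]{Kac}, a contradiction. We choose $\kappa\geq 2$ bounding all $|(\eta,\alpha_t)|$ for these finitely many $\eta$.

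Put $M=(\alpha,\eps)$. Whenever $\alpha=w\alpha_s$, the root $\eta=-w^{-1}\eps$ is positive by (R3), and $(\eta,\alpha_s)=-M$. Choose $(w,s)$ so that the sum of the coefficients of $\eta$ is minimal. Let $t\neq s$ and $a=(\eta,\alpha_t)$.

If $m_{st}=2$, comparison with the pair $(wt,s)$ gives $a\leq 0$. If $m_{st}=3$, passing to the pair $(wts,t)$ changes the sum by $M-2a$, so $a\leq M/2$. Suppose that $a\geq 2$. Then $\alpha$ is the sum of the roots $-w\alpha_t$ and $w(\alpha_s+\alpha_t)$, whose products with $\eps$ are $a\geq2$ and $M-a\geq 2$. These roots cross $\alpha$, so they are not contained in $\eps$. Hence they dominate $\eps$, and (a) holds.

If no $t$ has $a\geq2$, then $\eta\in\mathcal X$. Its support $J$ is affine because $M>\kappa$, and $s\notin J$ because $M>2$. This is (b).
\end{proof}

\section{Right-angled buildings}\label{sec:ra}

In this section $(W,S)$ is right-angled, and $s^\perp=\{t\in S\mid m_{st}=2\}$. Our groups are subgroups of the universal groups of De Medts, Silva and Struyve \cite{DSS}, defined by relations between local actions. Relations between the signs of local actions were used on trees by Radu \cite{Rad17}. The relations chosen here can be read inside a single apartment, but impose nothing along a minimal gallery.

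\subsection{Constructing automorphisms}

Choose a finite field $k_s$ for each $s\in S$, and let $\Gamma$ be the graph product of their additive groups, in which $k_s$ and $k_t$ commute when $m_{st}=2$. The set $\Delta=\Gamma$, with the cosets $x\cdot k_s$ as $s$-panels, is the building of type $(W,S)$ whose $s$-panels have $|k_s|$ chambers; see \cite{Dav} and \cite{DSS}. An \textbf{$s$-block} is a residue of type $\{s\}\cup s^\perp$, labelled by $s$.

\begin{lemma}\label{lem:portrait}
Let $c,c'\in\Delta$. For each $s\in S$, let $\rho_s\colon\Delta\to k_s^\times$ be constant on $s$-blocks. There is a unique $g\in\Aut(\Delta)^+$ with $g(c)=c'$ and
$$g(x\cdot a)=g(x)\cdot(\rho_s(x)a)\qquad\text{for all }x\in\Delta,\ s\in S,\ a\in k_s.$$
\end{lemma}

\begin{proof}
The formula $x*a=x\cdot(\rho_s(x)^{-1}a)$ defines a free action of $k_s$ whose orbits are the $s$-panels. If $m_{st}=2$, then $\rho_s$ and $\rho_t$ are constant on $\{s,t\}$-residues, so the actions of $k_s$ and $k_t$ commute. We obtain a transitive right action $*$ of $\Gamma$. It is free, because a reduced word gives a gallery of reduced type. The required automorphism is $c*\gamma\mapsto c'\cdot\gamma$.
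\end{proof}

We write $\rho_s(g,x)$ for the \textbf{multipliers} of $g$. These automorphisms form a closed subgroup $\mathcal U\leq\Aut(\Delta)^+$, and
\begin{equation}\label{eq:cocycle}
\rho_s(gh,x)=\rho_s(g,hx)\,\rho_s(h,x).
\end{equation}
If $g\in\mathcal U$ fixes two chambers of an $s$-panel, then $\rho_s(g,\cdot)=1$ on that panel.

A gallery \textbf{crosses} an $s$-block if one of its steps of type $s$ lies in that block. Distinct steps of a minimal gallery cross distinct blocks. Consider two minimal galleries of the same type, starting at $c$ and $c'$. An element of $\mathcal U$ sending $c$ to $c'$ maps the first gallery to the second exactly when its multipliers take certain values on the blocks crossed by the first. A subgroup $G\leq\mathcal U$ is therefore Weyl-transitive if it has the following property.
\begin{itemize}
\item[$(*)$] Given $c,c'$, a minimal gallery starting at $c$, and non-zero values on the blocks that it crosses, some $g\in G$ with $g(c)=c'$ has these multipliers.
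\end{itemize}

Once $c$ is fixed, the \textbf{gate} of a residue is its chamber nearest to $c$. Let $D(x)$ be the set of $s\in S$ such that $\delta(c,x)s$ is shorter than $\delta(c,x)$. Its elements commute pairwise, and $x$ is the gate of its $t$-block if and only if $D(x)$ avoids $\{t\}\cup t^\perp$.

\begin{lemma}\label{lem:gate}
Suppose that $m_{tu}=\infty$ and that $x$ is the gate of both its $t$-block and its $u$-block. Then a minimal gallery starting at $c$ crosses at most one of these two blocks.
\end{lemma}

\begin{proof}
Let the gallery end at $d$ and lie in an apartment $A$. If it crosses the $t$-block, then $A$ contains the gate $x$, and the wall of $A$ through the $t$-panel of $x$ separates $x$ from $d$. If it crossed both blocks, then $\delta(x,d)$ would have reduced expressions beginning with $t$ and with $u$. This is impossible when $m_{tu}=\infty$.
\end{proof}

\subsection{Weyl-transitivity without strong transitivity}

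\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $k_s=\F_n$ for all $s$. We distinguish two cases.

\emph{Case 1: no two distinct generators commute.} Choose distinct $s,t,u\in S$, and let $G$ consist of the $g\in\mathcal U$ such that
$$\rho_s(g,x)\rho_t(g,x)\rho_u(g,x)=1\qquad\text{for all }x\in\Delta.$$
This is a closed subgroup by \eqref{eq:cocycle}. To check $(*)$, run through the chambers $x$ by increasing distance from $c$, and at $x$ assign values to the blocks with gate $x$. Since $|D(x)|\leq1$, at least two of the three blocks occurring in the relation at $x$ have gate $x$. By Lemma~\ref{lem:gate}, one of these carries no prescribed value, and we use it to satisfy the relation. Thus $G$ is Weyl-transitive.

Let $A$ be an apartment and $x\in A$. As $n\geq3$, some $h\in\mathcal U$ fixes $x$ and has $\rho_s(h,x)=\rho_t(h,x)=1\neq\rho_u(h,x)$. An element of $G$ sending $(A,x)$ to $(hA,x)$ would agree with $h$ on $A$, so it would have the same multipliers at $x$. Hence there is no such element.

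\emph{Case 2: some two distinct generators commute.} The diagram is connected and not complete, so there are $s,t,u$ with $m_{st}=m_{tu}=\infty$ and $m_{su}=2$. Let $\mathcal M$ be the group of functions $f\colon\Delta\to\F_n^\times$ that are constant on $t$-blocks and satisfy
$$f(x)\,f(x\cdot a\cdot b)=f(x\cdot a)\,f(x\cdot b)\qquad\text{for all }x\in\Delta,\ a\in k_s,\ b\in k_u.$$
It is invariant under $\mathcal U$, so $G=\{g\in\mathcal U\mid\rho_t(g,\cdot)\in\mathcal M\}$ is a closed subgroup.

Let $P$ be a panel of type $v\notin\{t\}\cup t^\perp$. Parallel panels in a right-angled building have the same type, so $\proj_P$ is constant on every panel of type different from $v$. Thus it is constant on $t$-blocks, and also on $s$-panels or on $u$-panels. It follows that every $\F_n^\times$-valued function of $\proj_P$ belongs to $\mathcal M$.

Between two consecutive $t$-steps of a minimal gallery, there is a step in such a panel $P$. The chambers before that step project to one chamber of $P$, and those after it to another. By multiplying a constant by functions of these projections, we obtain an element of $\mathcal M$ with arbitrary values on the $t$-blocks crossed by the gallery. The other multipliers are unconstrained, so $(*)$ holds.

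Finally, let $A$ be an apartment and let $R$ be an $\{s,u\}$-residue of $A$. Its four chambers lie in four distinct $t$-blocks. So some $h\in\mathcal U$ fixes them and has $\rho_t(h,\cdot)\neq1$ at exactly one of them. No element of $G$ agrees with $h$ on $A$, and $G$ is not strongly transitive.
\end{proof}

\subsection{Weyl-transitivity without a BN-pair}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Number the sides of the polygon cyclically, and let $s,t,u$ be the reflections in sides $0,3,5$. Then $m_{tu}=\infty$, and $\{s\}\cup s^\perp$ is disjoint from $\{t,u\}\cup t^\perp\cup u^\perp$. Take $k_s=\F_4=\{0,1,\omega,\omega^2\}$, and $k_v=\F_3$ for $v\neq s$.

For distinct $a,b\in\F_4$, define $o(a,b)=-o(b,a)\in\{\pm1\}$ by requiring $o(0,b)=o(b,\omega b)=1$ for $b\neq0$. If $(a_1,a_2,a_3,a_4)$ is a rearrangement of $(0,1,\omega,\omega^2)$, then
\begin{equation}\label{eq:triangle}
o(a_1,a_2)\,o(a_2,a_3)\,o(a_3,a_1)
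\end{equation}
is minus the sign of this rearrangement. Affine permutations of $\F_4$ are even, so they preserve \eqref{eq:triangle}. We transport $o$ to each $s$-panel by choosing an origin in it. The products \eqref{eq:triangle} are then preserved by $\mathcal U$.

Put $\sigma(g,x)=\rho_t(g,x)\rho_u(g,x)\in\F_3^\times=\{\pm1\}$. Let $G$ consist of the $g\in\mathcal U$ such that
\begin{equation}\label{eq:orient}
o(gx,gy)=\sigma(g,x)\,\sigma(g,y)\,o(x,y)
\end{equation}
for all distinct $s$-adjacent chambers $x,y$. This is a closed subgroup by \eqref{eq:cocycle}.

To check $(*)$, we again assign values to the blocks in order of the distance of their gates from $c$. Suppose that we reach a chamber $y$ with $s\in D(y)$, and let $x$ be the gate of its $s$-panel. The values already assigned determine $gx$, $gy$ and $\sigma(g,x)$. Since $D(y)\subseteq\{s\}\cup s^\perp$, the chamber $y$ is the gate of its $t$-block and of its $u$-block. One of them carries no prescribed value by Lemma~\ref{lem:gate}, and we use it to ensure \eqref{eq:orient} for $(x,y)$. In the end \eqref{eq:orient} holds for every pair that contains the gate of its panel. It follows for the other pairs from the invariance of \eqref{eq:triangle}. So $G$ is Weyl-transitive.

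If $G$ were strongly transitive with respect to some system of apartments, some $g\in G$ would stabilize an apartment $A$ and exchange two $s$-adjacent chambers $x,y\in A$. By \eqref{eq:cocycle} and \eqref{eq:orient}, we would have $\sigma(g^2,x)=\sigma(g,y)\sigma(g,x)=-1$. But $g^2$ fixes $A$ pointwise, so $\sigma(g^2,x)=1$.
\end{proof}

\section{Simply laced buildings}\label{sec:simply}

From now on, $(W,S)$ is irreducible and simply laced with $|S|\geq2$. Then $\Delta$ has a thickness $q+1$. Each residue of rank~$2$ is either a projective plane of order $q$ or a \textbf{digon} (a product of two panels), and each panel lies in a plane. We prove the following more precise form of Theorem~\ref{thm:C}.

\begin{primeC}
Suppose that all prime divisors of $q$ are sufficiently large in terms of $(W,S)$. Let $G\leq\Aut(\Delta)^+$ be closed and chamber-transitive, and let $c\in\Delta$. Then $q$ is a power of a prime $p$, and $G_c$ has an open normal pro-$p$ subgroup which is transitive on the apartments containing $c$.
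\end{primeC}

\subsection{From non-discreteness to chamber-transitivity}\label{sub:panel}

Corollary~\ref{cor:D} follows from Theorem~\ref{thm:C} and the next proposition, which holds for all $q$. The second half of its proof is the argument of \cite[\S3.2]{Rad19}.

\begin{proposition}
If $G\leq\Aut(\Delta)^+$ is non-discrete and transitive on the panels of each type, then it is chamber-transitive.
\end{proposition}

\begin{proof}
Let $1\neq g\in G$ fix a chamber $c$ and all its neighbors. Let $d$ be a chamber moved by $g$, as close to $c$ as possible. The last two steps of a minimal gallery from $c$ to $d$ lie in a residue $R$ of rank~$2$. Put $e=\proj_R c$. Then $g$ fixes pointwise both panels of $R$ through $e$, and it stabilizes the panel of the last step. If $d$ were opposite $e$ in $R$, that panel would be opposite a panel through $e$, and $g$ would fix $d$. So $R$ is a plane, and $g$ induces on it a non-trivial elation. Let $x$ be its center, $\ell$ its axis and $k\geq2$ its order.

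Suppose that $G$ is not chamber-transitive. Color one orbit of chambers blue and the others red. All panels of a given type have the same numbers $b\geq1$ of blue and $r\geq1$ of red chambers. Counting in $R$ shows that these numbers agree for the two types of $R$. For each line $m\neq\ell$ through $x$, the group generated by the elation acts freely on the points of $m$ other than $x$. Hence $(b,r)$ is congruent modulo $k$ to $(1,0)$ or to $(0,1)$, according as the flag $(x,m)$ is blue or red. These $q$ flags thus have the same color, say blue. Then $r=1$ and $k$ divides $r$, which is absurd.
\end{proof}

\subsection{From chamber-transitivity to a torus}\label{sub:torus}

In the rest of the paper, $G$ is closed and chamber-transitive, and all prime divisors of $q$ exceed $11$.

\begin{theorem}[Kantor {\cite[Theorem~A]{Kan}}]
If a group of collineations of a projective plane of finite order $q$ is flag-transitive, then either the plane is Desarguesian and the group contains $\PSL_3(q)$, or the group is a Frobenius group of odd order $(q^2+q+1)(q+1)$.
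\end{theorem}

The stabilizer of a residue is transitive on its chambers, and $q+1$ is even. So $q=p^f$ for a prime $p$, and the group induced on each plane contains $\PSL_3(q)$. The stabilizer of a panel therefore induces on it a group between $\PSL_2(q)$ and $\mathrm{P\Gamma L}_2(q)$.

For $x\in\Delta$ and $s\in S$, let $V_s(x)\cong(\F_q,+)$ be the Sylow $p$-subgroup fixing $x$ of this copy of $\PSL_2(q)$ on the $s$-panel of $x$. It is simply transitive on the other chambers of the panel. Let $U_x$ be the group of all $g\in G_x$ that induce an element of $V_s(x)$ for every $s$. It is open and normal in $G_x$.

If $R$ is a plane containing $x$, its \textbf{unipotent group} at $x$ is the group of unitriangular matrices with respect to the flag $x$. If $R$ is a digon of type $\{s,t\}$, it is $V_s(x)\times V_t(x)$.

\begin{lemma}\label{lem:U}
Let $x\in\Delta$.
\begin{enumerate}[(i)]
\item If $g\in U_x$ fixes a chamber $y$, then $g\in U_y$.
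\item The group $U_x$ is pro-$p$.
\item On each residue of rank $2$ containing $x$, the group $U_x$ induces the unipotent group at $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with a digon $R$ of type $\{s,t\}$. Let $N\leq G$ be the group stabilizing each $t$-panel of $R$, and let $P$ be one of these panels. Suppose that $N$ acts trivially on $P$. Considering the action of the stabilizer of $P$ on the $q$ other $t$-panels, we see that $\PSL_2(q)$ is a quotient of a subgroup of $\Sym(q)$. In a minimal such subgroup, a proper point stabilizer maps to a proper subgroup of index at most $q$ in $\PSL_2(q)$. There is no such subgroup for $q>11$. So $N$ induces on $P$ a non-trivial normal subgroup of the full induced group, and hence one with socle $\PSL_2(q)$. As $N$ commutes with the projections between the $t$-panels of $R$, these projections identify the copies of $\PSL_2(q)$. Moreover the group induced on $R$ contains $\PSL_2(q)\times\PSL_2(q)$.

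Thus, in a residue of rank~$2$ of either kind, an element of $G_x$ is unipotent if and only if it acts on the two panels through $x$ by elements of $V_s(x)$ and $V_t(x)$. It then has the same property at every chamber of the residue that it fixes. This gives (i) when $y$ is adjacent to $x$. The general case follows, since $g$ fixes a minimal gallery from $x$ to $y$.

For (ii), let $g\in U_x$ induce a permutation of order prime to $p$ on a ball centered at $x$. Then $g$ fixes all neighbors of $x$. By (i) and induction, it fixes the ball.

For (iii), note that $G_x/U_x$ embeds in $\mathrm{\Gamma L}_1(q)^S$, so its derived subgroup has order prime to $p$. The unipotent group is a $p$-group that contains the image of $U_x$ and lies in the derived subgroup of the image of $G_x$. It thus equals the image of $U_x$.
\end{proof}

Fix a chamber $c$ and a generator $\zeta$ of $\F_p^\times$.

\begin{proposition}\label{prop:torus}
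There is an apartment $A$ containing $c$, which we identify with $W$ so that $c=1$, with the following properties.
\begin{enumerate}[(i)]
\item The stabilizer of $A$ is transitive on $A$. If $G_A$ denotes the pointwise stabilizer, then $G_x=U_xG_A$ for all $x\in A$.
\item There is a homomorphism $Q/(p-1)Q\to G_A$, $v\mapsto h_v$, such that $h_v$ acts by conjugation on each $V_s(w)$, $w\in W$, as multiplication by $\zeta^{(w\alpha_s,v)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since its derived subgroup is a $p'$-group, $G_c/U_c$ has a normal Hall $p'$-subgroup. By the Schur--Zassenhaus theorem, this lifts to a finite group $T\leq G_c$, unique up to conjugation by $U_c$.

Let $t\in S$ and let $P$ be the $t$-panel of $c$, identified with the projective line so that $c$ is the first coordinate axis. Write $\mathrm{diag}(\zeta,\zeta^{-1})$ as a product of unipotent matrices in $\SL_2(q)$. By Lemma~\ref{lem:U}(iii), each factor is induced by an element of some $U_x$ with $x\in P$. Let $h\in G_c$ be the product of these elements.

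In a plane containing $P$, we may view $P$, up to duality, as the set of points of a line. Each factor acts as a unipotent element of $\SL_3(q)$ preserving that line. So $h$ acts as a triangular matrix with diagonal $(\zeta,\zeta^{-1},1)$. (A semilinear change of coordinates on $P$ does not affect this, as $\zeta\in\F_p$.) In a digon of type $\{s,t\}$ containing $P$, each factor acts on the $s$-coordinate by an element of $V_s(c)$. Therefore $h$ acts on $V_s(c)$ as $\zeta^{(\alpha_s,\alpha_t)}$ for every $s$.

Let $h_{\alpha_t}$ be the element of $T$ in the coset $hU_c$. As $T$ embeds in $\mathrm{\Gamma L}_1(q)^S$, these elements commute and have order dividing $p-1$. This defines $h_v\in T$ for all $v\in Q$.

Let $A$ be the set of chambers fixed by $T$. It is convex. The $p'$-group $T$ acts by $\F_p$-affine maps on $P\setminus\{c\}$, so it has a fixed point there. This fixed point is unique since $\zeta^2\neq1$. If $x=gc\in A$ with $g\in G$, then $T$ and $gTg^{-1}$ are two lifts of the Hall $p'$-subgroup of $G_x/U_x$, so they are conjugate under $U_x$. Hence $N_G(T)$ is transitive on $A$. Thus $A$ is convex and thin, which means that it is an apartment. The conjugacy of lifts also gives $G_x=U_xN_{G_x}(T)$, and $N_{G_x}(T)\leq G_A$. This proves (i).

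The formula in (ii) holds for $w=1$. It passes from $w$ to $wu$, for $u\in S$, by a computation in a residue of rank at most~$2$, on which $h_v$ acts diagonally. Indeed, let $\chi_s$ be the scalar on $V_s(w)$. The scalar on $V_s(wu)$ is $\chi_s^{-1}$, $\chi_s$ or $\chi_s\chi_u$ according as $m_{su}$ is $1$, $2$ or $3$. In these three cases $u\alpha_s$ is $-\alpha_s$, $\alpha_s$ or $\alpha_s+\alpha_u$.
\end{proof}

Put $T_0=\{h_v\mid v\in Q\}$. The \textbf{weight} of a root $\alpha$ is the character $h_v\mapsto\zeta^{(\alpha,v)}$ of $T_0$. Two roots $\alpha,\alpha'$ have the same weight exactly when
\begin{equation}\label{eq:congruence}
(\alpha,v)\equiv(\alpha',v)\pmod{p-1}\qquad\text{for all }v\in Q.
\end{equation}
In particular, roots of the same weight do not cross.

\subsection{About augmentation ideals}

For a group $X$, let $I_X$ be the augmentation ideal of the abstract group algebra $\F_p[X]$. The point of the next two lemmas is that their bounds do not depend on $q$.

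\begin{lemma}\label{lem:heis}
Let $U$ be a group, $Z$ a normal subgroup, and $X,Y$ subgroups containing $Z$. Suppose that $U/Z$ is the unipotent group of a plane or a digon over $\F_q$, and that $X/Z$ and $Y/Z$ are its two simple root groups. Let $v$ be a vector of an $\F_p[U]$-module with $I_X^mv=I_Y^mv=0$, where $m<p$. Then $I_U^{4m^4}v=0$.
\end{lemma}

\begin{proof}
Let $M=\F_p[U]v$. The submodules $I_Z^iM$ form a filtration of length at most $m$. Each quotient is generated by the image of $I_Z^iv$, whose elements satisfy the same hypothesis as $v$. It therefore suffices to obtain the exponent $4m^3$ when $Z=1$. If $U$ is abelian, the exponent $2m$ works.

Let $U$ be the unitriangular group, with center $C$. Choose $1\neq y\in Y$. Let $\mathfrak a_i$ be the ideal of the commutative algebra $\F_p[XC]$ generated by the augmentation ideal of $y^iXy^{-i}$, so that $\mathfrak a_i^m$ kills $y^iv$. Since $(y-1)^mv=0$, the vector $v$ is a linear combination of $yv,\dots,y^mv$. It is thus killed by $\mathfrak a_1^m\cdots\mathfrak a_m^m$, as well as by $\mathfrak a_0^m$. For $1\leq i\leq m<p$, the groups $X$ and $y^iXy^{-i}$ generate $XC$. So $I_{XC}=\mathfrak a_0+\mathfrak a_i$, and $I_{XC}^{2m}\subseteq\mathfrak a_0^m+\mathfrak a_i^m$. Multiplying these $m$ inclusions gives $I_C^{2m^2}v=0$.

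Now filter $M$ by the submodules $I_C^iM$. There are at most $2m^2$ quotients, and the abelian case applies to each of them.
\end{proof}

Let $\Delta'$ be a residue of type $J$ with $|J|\geq2$. Let $K(\Delta')$ be the pointwise stabilizer of $\Delta'$ in $U_x$, for $x\in\Delta'$. By Lemma~\ref{lem:U}(i), it does not depend on $x$. The stabilizer of $\Delta'$ acts on $\Hom(K(\Delta'),\F_p)$ by $(g\psi)(k)=\psi(g^{-1}kg)$. For $s\notin J$ and $x\in\Delta'$, an $\F_p$-linear form on $V_s(x)$ gives an element of this module.

\begin{lemma}\label{lem:depth}
For each $n\geq1$ there is an integer $m(n)$, depending only on $n$, with the following property. Suppose that $p>m(n)$. If $x,y\in\Delta'$ are at distance at most $n$ and $\psi$ is a linear form on $V_s(x)$ with $s\notin J$, then $I_{U_y}^{m(n)}\psi=0$ in $\Hom(K(\Delta'),\F_p)$.
\end{lemma}

\begin{proof}
Say that $y\in\Delta'$ has \textbf{depth} at most $m$ if $I_{U_y}^m\psi=0$. Suppose that $y$ lies in the $t$-panel of $x$, with $t\in J$. Then $\psi$ factors through the action of $K(\Delta')\leq U_y$ on the $\{s,t\}$-residue of $x$. The group $U_y$ acts on that residue as a nilpotent group of class at most~$2$, so $y$ has depth at most $2$.

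Now let $R\subseteq\Delta'$ be a residue of rank~$2$. Suppose that $z\in R$ and all its neighbors in $R$ have depth at most $m$. Let $y\in R$, choose an apartment of $R$ containing $y$ and $z$, and let $z'$ be opposite $z$ in it. Let $Z=K(R)$. By Lemma~\ref{lem:U}, each root group of this apartment has the form $X/Z$, where $X\leq U_{x'}$ for every chamber $x'$ of the root.

The two simple roots at $z'$ each contain a neighbor of $z$. By Lemma~\ref{lem:heis}, the chamber $z'$ has depth at most $m'=4m^4$. The two simple roots at $y$ each contain $z$ or $z'$, so $y$ has depth at most $4m'^4$, provided that $p>m'$.

A bound for a chamber and all its neighbors therefore gives a bound for each of these neighbors and all of theirs. The lemma follows by induction on $n$.
\end{proof}

\subsection{Measuring the failure of strong transitivity}

In this subsection and the next, the sets $E$ and $E'$ are finite subsets of $A=W$ containing $1$. Let $U_E$ be the pointwise stabilizer of $E$ in $U_c$. It is normalized by $G_A$, and it lies in $U_x$ for all $x\in\conv(E)$. For a character $\lambda\colon T_0\to\F_p^\times$, let $\Phi_\lambda(E)$ be the set of roots of weight $\lambda$ in $\Phi(E)$.

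If $T_0$ acts on a finite $p$-group $X$, the composition factors of $X$ as a group with operators have order $p$. Let $[X]_\lambda$ be the number of those on which $T_0$ acts by $\lambda$. Recall that $q=p^f$. We define the \textbf{defect}
$$d_\lambda(E)=f\,|\Phi_\lambda(E)|-[U_c/B]_\lambda+[U_E/B]_\lambda,$$
where $B$ is the pointwise stabilizer in $U_c$ of a ball around $c$ containing $E$. It does not depend on the ball. We have $d_\lambda(E)=d_\lambda(\conv(E))$ and $d_\lambda(\{1\})=0$.

\begin{lemma}\label{lem:defect}
\begin{enumerate}[(i)]
\item Let $x_1,\dots,x_k\in\conv(E)$ and $s_1,\dots,s_k\in S$ be such that the roots $x_i\alpha_{s_i}$ are distinct and contain $E$. Then
$$d_\lambda(E\cup\{x_1s_1,\dots,x_ks_k\})-d_\lambda(E)=\Big[\operatorname{coker}\Big(U_E\to\prod_iV_{s_i}(x_i)\Big)\Big]_\lambda.$$
\item If $\Phi_\lambda(E)\subseteq\Phi_\lambda(E')$, then $0\leq d_\lambda(E)\leq d_\lambda(E')$.
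\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the set $\Phi(E)$ increases by the $k$ given roots, and $U_E$ is replaced by the kernel of the displayed map. The formula follows from Proposition~\ref{prop:torus}(ii).

One can pass from a finite convex set to a larger one by repeatedly adding an adjacent chamber and taking the convex hull. Each such step is an instance of (i) with $k=1$. It does not decrease $d_\lambda$, and it leaves $d_\lambda$ unchanged unless the new root has weight $\lambda$. Under the hypothesis of (ii), we thus have $0\leq d_\lambda(E)\leq d_\lambda(E\cup E')=d_\lambda(E')$.
\end{proof}

\subsection{From the torus to strong transitivity}

We now specify how large $p$ must be. Let $\kappa$ be as in Lemma~\ref{lem:split}. Let $\ell_0\geq1$ bound the numbers $-(\alpha_s,\theta)$, where $\theta$ is the null root of an affine $W_J$ and $s\notin J$. Choose $n_0$ with the following property: if $F$ is an affine residue with null root $\theta$ and $\beta$ is a root of $F$, then every chamber of $F$ in the slab $(-\beta)\cap(\beta+\theta)$ is within distance $n_0$ of a chamber of $F$ just beyond $\beta$. This is possible because $F$ is a Euclidean Coxeter complex of one of finitely many types. We assume that
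$$p>p_0:=\max\{11,\ \kappa,\ (\ell_0+2)^2,\ m(n_0+1)\}.$$

\begin{proposition}\label{prop:main}
We have $d_\lambda(E)=0$ for all $\lambda$ and $E$.
\end{proposition}

\begin{proof}
Suppose not. If $d_\lambda(E)>0$, then $\Phi_\lambda(E)\neq\emptyset$. Choose such a pair $(\lambda,E)$ for which the maximal height $L$ of a root in $\Phi_\lambda(E)$ is as small as possible. Subject to this, let $\Psi=\Phi_\lambda(E)$ be minimal for inclusion. We keep $\lambda$, $L$ and $\Psi$, and free the letter $E$. Only one root has height $L$, and it has weight $\lambda$. With Lemma~\ref{lem:defect}(ii), we therefore have the following, for every $E$.
\begin{enumerate}[(M1)]
\item If $\mu\neq\lambda$ and all roots of $\Phi_\mu(E)$ have height at most $L$, then $d_\mu(E)=0$.
\item If $\Phi_\lambda(E)\subsetneq\Psi$, then $d_\lambda(E)=0$. If $\Phi_\lambda(E)=\Psi$, then $d_\lambda(E)>0$.
\end{enumerate}
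A root of weight $\lambda$ that is dominated by a root of $\Psi$ belongs to $\Psi$. Since roots of the same weight do not cross, (R3) gives
\begin{equation}\label{eq:closed}
\Phi_\lambda(y)\subseteq\Psi\quad\text{whenever $y$ is just beyond a root of $\Psi$.}
\end{equation}

Distinct simple roots cross. So if $\Psi$ consisted of simple roots, it would be $\{\alpha_s\}=\Phi(\{1,s\})$ for some $s$, and (M2) would contradict Lemma~\ref{lem:U}(iii). As in the proof of Lemma~\ref{lem:height}(ii), some root of $\Psi$ is therefore a sum of two positive roots. Among all decompositions
$$\alpha=\beta+\gamma\qquad(\alpha\in\Psi,\ \beta,\gamma\text{ positive roots}),$$
we choose one for which $\min(\hgt\beta,\hgt\gamma)$ is \emph{maximal}. Note that $\beta$ and $\gamma$ do not have weight $\lambda$. By \eqref{eq:congruence},
\begin{equation}\label{eq:one}
(\eta,\beta)\equiv(\eta,\gamma)\equiv1\pmod{p-1}\qquad\text{for all }\eta\in\Psi.
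\end{equation}

\begin{claim}\label{cl:1}
Some root of $\Psi$ dominates $\beta$ or $\gamma$.
\end{claim}

\begin{claimproof}
Suppose not. Let $R$ be the residue given by Lemma~\ref{lem:height}(i), and let $e$ be its chamber in $\beta\cap\gamma$. Consider a root $\eta\in\Psi\setminus\{\alpha\}$ with $\eta\notin\Phi(e)$. We look for a chamber $y_\eta\in\beta\cap\gamma$ just beyond $\eta$ such that all roots of $\Phi(y_\eta)$ have height at most $L$.

By (R3), none of $\alpha,\beta,\gamma$ dominates $\eta$, because $\eta\notin\Phi(R)=\Phi(e)\cup\{\alpha,\beta,\gamma\}$. Hence $(\eta,\beta)\leq1$ and $(\eta,\gamma)\leq1$. Suppose that both products are $1$. Then $(\eta,\alpha)=2$, so $\eta$ dominates $\alpha$ and $\hgt\eta>\hgt\alpha$. If for instance $\hgt\gamma<\hgt\beta$, the decomposition $\eta=\beta+(\eta-\beta)$ contradicts our maximal choice.

By \eqref{eq:one}, we may thus assume that $(\eta,\gamma)\leq-2$, so that $-\eta\subseteq\gamma$. If also $(\eta,\beta)\leq-2$, then Lemma~\ref{lem:height}(ii) provides $y_\eta$. Otherwise $(\eta,\beta)=1$, and Lemma~\ref{lem:height}(i) applies to $\eta=\beta+(\eta-\beta)$ or to $\beta=\eta+(\beta-\eta)$. The resulting residue contains a chamber of $\beta$ just beyond $\eta$, which we take as $y_\eta$.

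Let $E$ consist of $1$, $e$ and these chambers $y_\eta$. Then $E\subseteq\beta\cap\gamma\subseteq\alpha$, and $\Phi_\lambda(E)=\Psi\setminus\{\alpha\}$ by \eqref{eq:closed}. All roots of $\Phi(E)\cup\{\beta,\gamma\}$ have height at most $L$. Apply (M1) and Lemma~\ref{lem:defect}(i) to the two neighbors of $e$ in $R$. We find that $U_E$ maps onto the abelianization of the unipotent group at $e$ of the plane containing $R$. It thus maps onto the whole unipotent group, and in particular its image contains the root group of $\alpha$.

Let $x$ be a neighbor of $e$ in $R$, and let $xs\in R$ be just beyond $\alpha$. The root group of $\alpha$ fixes $x$ and induces $V_s(x)$. Therefore $d_\lambda(E\cup\{x,xs\})=d_\lambda(E\cup\{x\})$. By (M2), the left side is positive and the right side is zero.
\end{claimproof}

Let $\eps\in\{\beta,\gamma\}$ be dominated by a root of $\Psi$, and let $\Psi_\eps$ be the set of roots of $\Psi$ that dominate it. For $\eta\in\Psi_\eps$ we have $(\eta,\eps)\geq p$ by \eqref{eq:one}. By (R2) and our maximal choice, $\eta$ is not a sum of two roots dominating $\eps$. Lemma~\ref{lem:split} thus gives a chamber $x_\eta$, a type $s_\eta$ and an affine residue $F_\eta\ni x_\eta$ such that
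$$\eta=x_\eta\alpha_{s_\eta},\qquad s_\eta\text{ is not a type of }F_\eta,\qquad \eps\text{ is a root of }F_\eta.$$
Note that $F_\eta\subseteq\eta$. Let $\theta_\eta$ be the null root of $F_\eta$. Since $(\eta,\eps)\neq0$, the type $s_\eta$ is joined to the type of $F_\eta$ in the diagram, so $1\leq-(\eta,\theta_\eta)\leq\ell_0$.

Fix one of these null roots, and call it $\theta$. Let $k\geq0$ be the largest integer for which the set
$$\Omega=\{\eta\in\Psi_\eps\mid\theta_\eta=\theta,\ (\eta,\eps+k\theta)>0\}$$
is non-empty, and put $\pi=\eps+k\theta$. For $\eta\in\Omega$ we have $0<(\eta,\pi)\leq-(\eta,\theta)\leq\ell_0$. In particular $k\geq1$, so $\pi$ dominates $\eps$. By \eqref{eq:congruence}, the integers $a=(\eta,\pi)$ and $\ell=-(\eta,\theta)$ do not depend on $\eta\in\Omega$. Put
$$\eta^\flat=r_\pi\eta=\eta-a\pi\qquad(\eta\in\Omega).$$
The root $\eta^\flat$ contains $F_\eta$, and $(\eta^\flat,\eps)\geq p-2\ell_0>2$. So $\eta^\flat$ dominates $\eps$. If $a=1$, then $\eta=\pi+\eta^\flat$ would be a sum of two roots dominating $\eps$. Hence $a\geq2$, and $\eta$ dominates $\pi$. The roots $\pi$ and $\eta^\flat$ are positive and have height less than $L$.

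The roots $\eta^\flat$ have a common weight $\mu$. Let $\nu$ be the weight of $\pi$. Modulo $p-1$, the product of a root of weight $\lambda$ with a root of weight $\lambda$, $\mu$ or $\nu$ is respectively $2$, $2-a^2$ or $a$. None of these is congruent to $-1$, $0$ or $1$. So (R3) gives the following.
\begin{itemize}
\item[$(\dagger)$] If $y$ is just beyond $\eta\in\Psi$, then every root of weight $\lambda$, $\mu$ or $\nu$ in $\Phi(y)$ is equal to $\eta$ or dominated by $\eta$.
\end{itemize}
These products also show that $\mu\neq\lambda$. Roots of weight $\lambda$ or $\mu$ have product $-\ell$ with $\theta$ modulo $p-1$. So for $\eta\in\Omega$, no root of $F_\eta$ has weight $\lambda$ or $\mu$. In particular $\nu\neq\lambda$.

\begin{claim}\label{cl:2}
No root of $\Psi$ dominates $\eta$ or $\eta^\flat$ for $\eta\in\Omega$, and no root of $\Psi\setminus\Omega$ dominates $\pi$.
\end{claim}

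\begin{claimproof}
Suppose that $\eta'\in\Psi$ dominates $\xi\in\{\eta,\eta^\flat,\pi\}$. As $\xi$ dominates $\eps$, we have $\eta'\in\Psi_\eps$. The residue $F_{\eta'}$ meets $\eps\subseteq\xi$, whereas $x_{\eta'}\notin\xi$ by (R3). So $\xi$ is a root of $F_{\eta'}$, and $(\xi,\eps)\leq2$. This forces $\xi=\pi$. By (R4), the vector $k\theta$ is then a multiple of $\theta_{\eta'}$. Hence $\theta_{\eta'}=\theta$ and $\eta'\in\Omega$.
\end{claimproof}

\begin{claim}\label{cl:3}
The chambers $x_\eta$ can be chosen so that the following holds. There is a finite set $\Sigma\subseteq\bigcup_{\eta\in\Omega}F_\eta$ of chambers just beyond $\pi$ such that, for each $\eta\in\Omega$, the chamber $x_\eta$ lies in $\conv(\Sigma)$ and within distance $n_0$ of $\Sigma\cap F_\eta$.
\end{claim}

\begin{claimproof}
Let $\eta\in\Omega$. We have $x_\eta\notin\pi$ by (R3). If $x_\eta\notin\pi+\theta$, then $x_\eta^{-1}(\pi+\theta)$ is a negative root whose support avoids $s_\eta$, so $(\eta,\pi+\theta)\geq0$. By the maximality of $k$ this product is $0$, and we can replace $x_\eta$ by $r_{\pi+\theta}x_\eta$. We may thus assume that $x_\eta$ lies in the slab $(-\pi)\cap(\pi+\theta)$.

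Consider a root containing all the chambers of $F_\eta$ just beyond $\pi$. Either it contains $F_\eta$, or it is a root of $F_\eta$ that does not cross $\pi$. In the second case it has the form $\pm(\pi+j\theta)$, and it contains the slab. So $x_\eta$ lies in the convex hull of those chambers, hence of finitely many of them. The condition on distances can be met by the definition of $n_0$.
\end{claimproof}

For each $\eta\in\Psi\setminus\Omega$, choose a chamber $y_\eta$ just beyond $\eta$. Put
$$E=\{1\}\cup\{y_\eta\mid\eta\in\Psi\setminus\Omega\}\cup r_\pi\Sigma,\qquad E'=E\cup\Sigma,$$
$$V=\prod_{\eta\in\Omega}V_{s_\eta}(x_\eta),\qquad V^\flat=\prod_{\eta\in\Omega}V_{s_\eta}(r_\pi x_\eta).$$
For $z\in\Sigma$, let $P_z$ be the panel of $\Delta$ containing $z$ and $r_\pi z$. Fix $z_0\in\Sigma$ and put $z_\infty=r_\pi z_0$. For $\eta\in\Omega$, let $\Delta_\eta$ be the residue of $\Delta$ with $\Delta_\eta\cap A=F_\eta$. Let $K$ be the subgroup of $U_E$ fixing all these residues pointwise. It is normal in $U_E$ and contained in $U_{E'}$.

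\begin{claim}\label{cl:4}
\begin{enumerate}[(i)]
\item The map $U_{E'}\to V$ is not surjective.
\item The group $U_E$ is transitive on $P_{z_0}\setminus\{z_\infty\}$.
\item The map $K\to V^\flat$ is surjective.
\end{enumerate}
\end{claim}

\begin{claimproof}
For $\eta\in\Omega$ and $z\in F_\eta$, a root of $\Phi(z)$ lies in $\Phi(x_\eta)$ or is a root of $F_\eta$. By $(\dagger)$, every root of weight $\lambda$ or $\mu$ in $\Phi(E')$ therefore belongs to $\Psi\setminus\Omega$ or is dominated by a root of $\Psi$. With Claim~\ref{cl:2}, we obtain $\Phi_\lambda(E')=\Psi\setminus\Omega$. Adding the chambers $x_\eta s_\eta$ for $\eta\in\Omega$ turns this set into $\Psi$. So (i) follows from (M2) and Lemma~\ref{lem:defect}(i).

A root of weight $\nu$ in $\Phi(E')$ is dominated by a root of $\Psi$, or is a root of some $F_\eta$ with $\eta\in\Omega$. In the second case its product with $\pi$ is $2$, so it equals $\pi+j\theta$, and $j\leq0$ if it comes from a chamber of $\Sigma\cup r_\pi\Sigma$. Thus all roots of $\Phi_\nu(E')$ have height at most $L$. Moreover $E\subseteq\pi$ by $(\dagger)$ and Claim~\ref{cl:2}. So (ii) follows from (M1) and Lemma~\ref{lem:defect}(i).

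By the first paragraph and Claim~\ref{cl:2}, the roots of $\Phi_\mu(E)$ have height at most $L$, and each $\eta^\flat$ contains $E$. Also $r_\pi x_\eta\in\conv(E)$. By (M1) and Lemma~\ref{lem:defect}(i), the map $U_E\to V^\flat$ is surjective.

Now $\theta$ is orthogonal to the roots of $F_\eta$, so $h_\theta$ fixes all neighbors of $x_\eta$ in $\Delta_\eta$. Its order is prime to $p$. By Lemma~\ref{lem:U}(ii), applied to the closure of the group induced on the building $\Delta_\eta$, it acts trivially on $\Delta_\eta$. Hence $uh_\theta u^{-1}h_\theta^{-1}\in K$ for all $u\in U_E$. The image of this commutator in $V^\flat$ is the image of $u$ multiplied by $1-\zeta^{-\ell}\neq0$. This proves (iii).
\end{claimproof}

We can now reach a contradiction. Let $\mathcal R$ be the space of linear forms on $V$ that vanish on the image of $U_{E'}$. It is invariant under $G_A$, and it contains some $\psi\neq0$ by Claim~\ref{cl:4}(i). Let $\dot r\in G$ stabilize $A$ and act on it as $r_\pi$. Then $\psi^\flat=\dot r\psi$ is a non-zero linear form on $V^\flat$. We will show that $\psi^\flat$ vanishes on $K$, contrary to Claim~\ref{cl:4}(iii).

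We regard forms on $V$ and $V^\flat$ as homomorphisms on the group $\bigcap_{\eta\in\Omega}K(\Delta_\eta)$, which contains $K$. This group is normalized by $U_E$, $G_A$ and $\dot r$. By Claim~\ref{cl:4}(ii), there is $u\in\dot rU_E\dot r^{-1}$ that moves $z_\infty$. It lies in $U_z$ for every $z\in\Sigma$. Each $r_\pi x_\eta$ is within distance $n_0+1$ of $\Sigma\cap F_\eta$. Lemma~\ref{lem:depth}, applied to each component of $\psi^\flat$, gives $(u-1)^m\psi^\flat=0$ with $m=m(n_0+1)<p$. So $\psi^\flat$ is a linear combination of the forms $u^i\psi^\flat$ with $1\leq i\leq m$. It suffices to show that each of these vanishes on $K$.

Since $0<i<p$, we have $u^iz_\infty\neq z_\infty$. By Claim~\ref{cl:4}(ii), there is $v\in U_E$ with $vz_0=u^iz_\infty$. The element $g=v^{-1}u^i\dot r$ fixes $z_0$ and stabilizes every panel $P_z$ with $z\in\Sigma$. As $z=\proj_{P_z}z_0$, it fixes $\Sigma$ pointwise, and hence it fixes $x_\eta$ for each $\eta\in\Omega$. By Proposition~\ref{prop:torus}(i), we can write $g=g_1g_2$ with $g_1\in U_{z_0}$ and $g_2\in G_A$. Then $g_1\in U_{x_\eta}$ for each $\eta\in\Omega$, so $g_1$ acts trivially on $V$ by conjugation. Thus $g\psi=g_2\psi\in\mathcal R$, and this form vanishes on $K\leq U_{E'}$. Finally $u^i\psi^\flat=v(g\psi)$ vanishes on $vKv^{-1}=K$, as required.
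\end{proof}

\begin{proof}[Proof of Theorem C$'$]
We know that $q=p^f$ and that $U_c$ is an open normal pro-$p$ subgroup of $G_c$. Let $A'$ be an apartment containing $c$, and let $\varphi\colon A\to A'$ be the isometry fixing $c$.

Suppose that $g\in U_c$ agrees with $\varphi$ on a finite convex set $E\ni c$, and let $x\in E$ and $s\in S$ be such that $xs\notin E$. By Proposition~\ref{prop:main} and Lemma~\ref{lem:defect}(i), the group $U_E$ maps onto $V_s(x)$. So some $u\in U_E$ sends $xs$ to $g^{-1}\varphi(xs)$. Then $gu$ agrees with $\varphi$ on $E\cup\{xs\}$, and hence on its convex hull.

Starting from $E=\{c\}$, we see that $\varphi$ agrees on every finite subset of $A$ with an element of $U_c$. Since $U_c$ is compact, one of its elements maps $A$ to $A'$.
\end{proof}

\end{document}
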